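# Induced Ramsey numbers of bounded-degree graphs: a square-root exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph of maximum degree $\Delta$ has $r$-colour induced Ramsey number at most $C(\Delta,r)\,n^{O(r^3\sqrt\Delta\,\log^{3/2}\Delta)}$. In all previous general bounds the exponent was at least linear in $\Delta$. For almost all $\Delta$-regular graphs we obtain the exponent $O(r^3\log\Delta)$.

## 1. Introduction

The induced Ramsey number $r_{\rm ind}(H;r)$ is the least order of a graph $\Gamma$ such that, in every $r$-colouring of $E(\Gamma)$, some induced copy of $H$ in $\Gamma$ is monochromatic.

Let $H$ have $n$ vertices and maximum degree at most $\Delta$. Łuczak and Rödl [13] proved that $r_{\rm ind}(H;2)$ is polynomial in $n$, and Fox and Sudakov [10] obtained the exponent $O(\Delta\log\Delta)$. Conlon, Fox and Zhao [7] obtained the exponent $2\Delta+8$ for every $r$. The best general bound we know of is due to Carenini [5]:
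$$r_{\rm ind}(H;r)\le C n^{\Delta+2}(\log n)^A,\tag{1}$$
where $A$ and $C$ depend on $\Delta$ and $r$. Hunter and Sudakov [12] proved a linear bound when the treewidth is also bounded. Conlon, Fox and Sudakov [6] asked whether the exponent can be made independent of $\Delta$.

The hosts in [5, 7, 10] work for all $H$ simultaneously. Such hosts need $n^{\Delta/2-o(1)}$ vertices (see [4]): there are $n^{(\Delta/2-o(1))n}$ labelled $\Delta$-regular graphs, and an $N$-vertex graph contains at most $N^n$ of them as induced subgraphs. We pass this barrier with a host that depends on $H$.

**Theorem 1.** There is an absolute constant $C_0$ with the following property. For all $\Delta,r\ge2$ there is $C=C(\Delta,r)$ such that every $n$-vertex graph $H$ of maximum degree at most $\Delta$ satisfies
$$r_{\rm ind}(H;r)\le C\,n^{C_0r^3\sqrt\Delta\,(\log\Delta)^{3/2}}.$$

For $0<\gamma\le1$, call $H$ *$\gamma$-sparse* if every set of $t\le\gamma n$ vertices spans at most $2t$ edges.

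**Theorem 2.** If $H$ is also $\gamma$-sparse, then
$$r_{\rm ind}(H;r)\le C(\Delta,r,\gamma)\,n^{C_0r^3\log\Delta}.$$

Theorem 2 applies to almost all $\Delta$-regular graphs, with $\gamma=1/(20\Delta^2)$. Indeed, in the configuration model the expected number of $t$-sets spanning at least $2t$ edges is at most
$$\binom nt\binom{\binom{\Delta t}2}{2t}\Big(\frac2{\Delta n}\Big)^{2t}\le\Big(\frac{6\Delta^2t}{n}\Big)^t,$$
and the sum over $1\le t\le\gamma n$ tends to $0$.

The constant $C_0$ is large, so Theorem 1 improves (1) only for $\Delta\ge\Delta_0(r)$. We do not settle the question from [6].

### Outline and credit

Each host edge is tagged with an $r$-tuple $(e_1,\dots,e_r)$ of edges of $H$. In a copy of colour $c$, the edge $e$ is represented by a host edge with $e_c=e$. This is what makes the copy induced. The other $r-1$ entries are free, and we use them to obtain the colour $c$.

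A host vertex consists of $K$ slots, each with $n^{O(r)}$ possible states. A slot stores one choice of the free entries. It can serve many edges at a vertex while being invisible to the others (Sections 2 and 3). We show that $O(r\log\Delta)$ slots can serve all neighbours whose images resemble a common reference vertex (Section 4). We then cut $H$ into pieces, each with its own reference vertex, so that every vertex needs only $O(\sqrt{\Delta\log\Delta})$ such groups of slots (Sections 5 and 6).

The slots use two ideas from cryptography: key distribution by symmetric polynomials (Blom [2], Blundo et al. [3]) and constant-rate conditional disclosure of secrets (Applebaum and Arkis [1]). Section 3 uses Frieze–Kannan regularity [11] and a form of the densification argument of [8]. Reference vertices also appear, in a different way, in the embedding method of Draganić and Sudakov [9].

### Conventions

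Logarithms are natural. We assume that $n$ is large, since small $n$ can be absorbed into $C$. We also assume that $H=(V,E)$ has no isolated vertices: attaching a pendant edge to each one at most doubles $n$, at the cost of halving $\gamma$.

Put $L=\lceil\sqrt{2\Delta\log\Delta}\,\rceil$ for Theorem 1 and $L=2$ for Theorem 2. Set
$$b=2L+5,\qquad k=2rb,\qquad \ell=\lfloor r\log\Delta\rfloor+1,\qquad K=k\ell.$$
We construct a host with at most $Cn^{728rK}$ vertices. Since $rK=O(r^3L\log\Delta)$, this proves both theorems.

For a function $h$ of two independent random variables, the *cut norm* $\|h\|_\square$ is the maximum of $|\mathbb E\,h(x,y)\psi(x)\psi'(y)|$ over all $[-1,1]$-valued functions $\psi,\psi'$.

## 2. The host graph

Let $m>K$ be a large constant, to be fixed in Section 6. Let $q$ be the least power of $2$ with $q^{2^m}\ge n^{56r}$, and consider the $\mathbb F_q$-vector space
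$$W=\mathbb F_q[t_1,\dots,t_m]/(t_1^2,\dots,t_m^2).$$
Then $n^{56r}\le|W|=q^{2^m}\le2^{2^m}n^{56r}$, and $q\to\infty$ with $n$.

### Types

A *type* is a pair $a=(a^+,a^-)\in\mathbb F_2^m\times\mathbb F_2^m$ with $a^+\cdot a^-=0$. Put $\langle a,a'\rangle=a^+\cdot a'^-+a^-\cdot a'^+$. A pair of types is *open* if $\langle a,a'\rangle=0$, and *closed* otherwise.

Let $U_a\subseteq W$ be the image of the operator $\mathsf d_a=\sum_i(a_i^+t_i+a_i^-\partial_i)$. Here $t_i$ acts by multiplication, and $\partial_i=\partial/\partial t_i$ is well defined on $W$ in characteristic $2$.

**Lemma 3.** If $(a,a')$ is closed, then $U_a+U_{a'}=W$. If it is open, then $|U_a+U_{a'}|\le|W|^{3/4}$.

*Proof.* From $t_i^2=\partial_i^2=0$ and $\partial_it_j+t_j\partial_i=\delta_{ij}$ we get
$$\mathsf d_a^2=0,\qquad \mathsf d_a\mathsf d_{a'}+\mathsf d_{a'}\mathsf d_a=\langle a,a'\rangle\,\mathrm{id}.$$
This gives the first claim. In the open case, $\mathsf d_{a'}$ commutes with $\mathsf d_a$, so it acts on $W/U_a$ with square zero. The cokernel of an operator with square zero has at least half the dimension of the space. Apply this twice. ∎

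### Vertices

A *state* is a triple $\xi=(a,\alpha,P)$ consisting of a type, a *point* $\alpha\in\mathbb F_q$, and a polynomial $P$ of degree less than $12$ with coefficients in $W$. For $\sigma\in W$ put
$$\rho_\sigma(\xi,\xi')=\frac{|W|}{|U_a+U_{a'}|}\;\mathbf 1\big[P(\alpha')+P'(\alpha)\in\sigma+U_a+U_{a'}\big].$$
This function is symmetric, and it equals $1$ when the types are closed.

The values of a uniformly random polynomial at up to $12$ distinct points are independent and uniform. Hence, if $\xi_1,\dots,\xi_t$ have distinct points and $t\le4$, then
$$\mathbb E_{P'}\prod_{i=1}^t\rho_\sigma\big(\xi_i,(a',\alpha',P')\big)=1\quad\text{for all }a',\alpha'.\tag{2}$$

A *slot* is an element of $[k]\times[\ell]$. The slots $(i,1),\dots,(i,\ell)$ form *block* $i$. The vertex set $X$ of the host consists of all tuples $x=(x[s])_s$ of states, one for each slot, in which the types in any two distinct slots are closed. Thus
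$$|X|\le(4^m|W|^{13})^K\le Cn^{728rK}.$$
The types and points of $x$ form its *header*.

Let $\Pi_{s,s'}(x,y)=2^{K^2}$ if $(s,s')$ is the only pair of slots for which the types of $x[s]$ and $y[s']$ are open. Let $\Pi_0(x,y)=2^{K^2}$ if there is no such pair. In all other cases these functions are $0$. Each of them satisfies
$$\|\Pi-1\|_\square=O_K(2^{-m})\tag{3}$$
whenever $x$ and $y$ are independent and have uniformly distributed headers.

To prove (3), first note that the permitted tuples of types have density at least $2^{-K^2-1}$ in $\mathbb F_2^{2mK}$. Indeed, random vectors $a_s^+$ are linearly independent with probability at least $1/2$. For a fixed order on the slots, the $K^2$ conditions $a_s^+\cdot a_{s'}^-=\mathbf 1[s<s']$ are then independent, and they give a permitted tuple.

Now expand $\Pi=\prod_{s,s'}\big(1\pm(-1)^{\langle a_s,a'_{s'}\rangle}\big)$. Up to sign, each nonconstant term is $(-1)^{Q}$ for a bilinear form $Q$ of rank at least $2m$. By Cauchy–Schwarz it has cut norm at most $2^{-m}$ on the whole space. Restricting to permitted tuples costs a factor $O_K(1)$.

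### Edges

Let $\mathcal U$ be the union of the spaces $U_a+U_{a'}$ over all open pairs. By Lemma 3, $|\mathcal U|\le16^m|W|^{3/4}$. Choose elements $\phi_c(v)\in W$, for $c\in[r]$ and $v\in V$, such that
$$\sum_{(c,v)\in S}\phi_c(v)\notin\mathcal U\quad\text{whenever }S\subseteq[r]\times V\text{ and }1\le|S|\le6r.\tag{4}$$
A random choice works, because $(rn+1)^{6r}16^m|W|^{-1/4}<1$.

Put $\phi_c(uv)=\phi_c(u)+\phi_c(v)$. For $\mathbf e=(e_1,\dots,e_r)\in E^r$ put $\phi(\mathbf e)=\sum_c\phi_c(e_c)$.

A *label* is a triple $\lambda=(\mathbf e,s,s')$, where $\mathbf e\in E^r$ and $s,s'$ are slots. Write $\bar\lambda=(\mathbf e,s',s)$, $\Pi_\lambda=\Pi_{s,s'}$ and
$$\nu_\lambda(x,y)=\Pi_\lambda(x,y)\,\rho_{\phi(\mathbf e)}(x[s],y[s']).$$
The host $\Gamma$ joins $x$ and $y$ when $\nu_\lambda(x,y)>0$ for some $\lambda$. This relation is symmetric, since $\nu_{\bar\lambda}(y,x)=\nu_\lambda(x,y)$. There are no loops, since every pair $(a,a)$ is open and $K>1$.

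From now on, fix an $r$-colouring of $E(\Gamma)$. Let $f_c(x,y)$ be the indicator that $xy$ is an edge of colour $c$.

## 3. A dense model and transference

Let $\delta>0$. In this section, implied constants depend only on $\Delta$ and $r$. We write $o(1)$ for a quantity that tends to $0$ as $\min(m,q)\to\infty$ with $\Delta,r,\delta$ fixed, uniformly in everything else.

**Lemma 4.** There is $M^*=M^*(K,\delta)$ with the following property. For each label $\lambda$ there are a partition of $X$ into at most $M^*$ classes and functions $g_{\lambda,c}:X^2\to[0,1]$, constant on products of classes, such that
$$\sum_cg_{\lambda,c}=1,\qquad g_{\bar\lambda,c}(y,x)=g_{\lambda,c}(x,y),\qquad\|\nu_\lambda(f_c-g_{\lambda,c})\|_\square\le\delta.$$

*Proof.* Given a partition, let $g_{\lambda,c}$ be the $\nu_\lambda$-weighted mean of $f_c$ on each product of classes, or $1/r$ if the weight is zero. Start from the trivial partition.

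If the last inequality fails for some $c$, the failure is witnessed by two $\pm1$-valued functions. Refine the partition by both. By Cauchy–Schwarz, the energy $\sum_c\mathbb E\,\nu_\lambda g_{\lambda,c}^2$ grows by at least $\delta^22^{-K^2}$. The energy is at most $\mathbb E\nu_\lambda\le2^{K^2}$, so the process stops after boundedly many steps. Use the same partition for $\lambda$ and $\bar\lambda$. ∎

We now describe the parts of $\Gamma$ in which we embed.

- A *key* is a symmetric polynomial in two variables, of degree less than $12$ in each, with coefficients in $W$. Let $\mathbf z=(z_\iota)$ be a family of independent uniformly random keys.
- A *template* $\tau$ assigns to each slot $s$ a key index $\iota(s)$ and a *shift* $\sigma_s\in W$. It uses each key index at most three times.
- A *seed* $\zeta$ is a header $(a_s,\alpha_s)_s$ together with polynomials $N_s$ of degree less than $12$ with coefficients in $U_{a_s}$. A random seed has a uniform header and, given the header, independent uniform $N_s$.

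These data generate the vertex $x(\tau,\mathbf z,\zeta)\in X$ with the header of $\zeta$ and the polynomials
$$P_s=z_{\iota(s)}(\alpha_s,\cdot)+\sigma_s+N_s.$$
A label $(\mathbf e,s,s')$ *links* $\tau$ to $\tau'$ if slot $s$ of $\tau$ and slot $s'$ of $\tau'$ have the same key index and their shifts sum to $\phi(\mathbf e)$.

**Lemma 5.** Generate at most four vertices from any templates, using common random keys and independent random seeds. Condition on headers in which all points are distinct. Then, relative to the uniform distribution, the polynomials have joint density
$$\prod\rho_{\sigma+\sigma'}(\xi,\xi').$$
The product is over unordered pairs of states $\xi,\xi'$ generated with the same key index, and $\sigma,\sigma'$ are their shifts.

*Proof.* Different keys are independent, so consider one key $z$. It generates states $\xi_1,\dots,\xi_t$ with $t\le12$. Extend their points to distinct points $\alpha_1,\dots,\alpha_{12}$.

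By interpolation, the values $z(\alpha_i,\alpha_j)$ for $i\le j$ and the values $N_i(\alpha_j)$ are all independent, and they are uniform in $W$ and $U_{a_i}$ respectively. So for $i<j\le t$ the pair $(P_i(\alpha_j),P_j(\alpha_i))$ is uniform subject to its sum lying in $\sigma_i+\sigma_j+U_{a_i}+U_{a_j}$. Every other value $P_i(\alpha_j)$ is uniform. These pairs and values are mutually independent, and they determine the polynomials. ∎

**Lemma 6.**

(a) For every template $\tau$ and every fixed $\psi:X\to[0,1]$,
$$\mathbb E_{\mathbf z}\big|\mathbb E_\zeta\,\psi(x(\tau,\mathbf z,\zeta))-\mathbb E_{x\in X}\psi(x)\big|=o(1).$$

(b) If $\lambda$ links $\tau$ to $\tau'$, then
$$\mathbb E_{\mathbf z}\|\Pi_\lambda f_c-g_{\lambda,c}\|_{\mathbf z}\le O(\delta^{1/8})+o(1).$$
Here $\|h\|_{\mathbf z}$ is the cut norm of $(\zeta,\zeta')\mapsto h\big(x(\tau,\mathbf z,\zeta),x(\tau',\mathbf z,\zeta')\big)$.

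*Proof.* (a) Let $\psi_0=\psi-\mathbb E_X\psi$. The second moment of the deviation is $\mathbb E\,\psi_0(x)\psi_0(x')$, where $x,x'$ are generated with common keys and independent seeds. By (3), inserting the factor $\Pi_0(x,x')$ changes this by $o(1)$. On the support of $\Pi_0$ all pairs of states are closed. So by Lemma 5 we may take $x,x'$ independent and uniform in $X$, at a cost of $O(1/q)$. By (3) again, the result is $o(1)$.

(b) Let $\lambda=(\mathbf e,s,s')$, and put
$$\rho(x,y)=\rho_{\phi(\mathbf e)}(x[s],y[s']),\qquad h=2^{-K^2}\Pi_\lambda(f_c-g_{\lambda,c}).$$
Then $|h|\le1$ and $\|\rho h\|_\square\le\delta$. By (3), $\|(\Pi_\lambda-1)g_{\lambda,c}\|_{\mathbf z}=O((M^*)^22^{-m})=o(1)$. So it suffices to prove
$$\mathbb E_{\mathbf z}\|h\|_{\mathbf z}^4\le O(\sqrt\delta)+o(1).\tag{5}$$

*Step 1: codegrees.* Write $x\sim y$ when $x$ is sampled with density $\rho(\cdot,y)$. All other variables in this step are uniform in $X$. By (2), four independent samples from $\rho(\cdot,y)$, for a uniform $y$, have joint law within $O(1/q)$ of uniform in total variation.

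Define
$$\Phi(x,x')=\mathbb E_y(\rho h)(x,y)(\rho h)(x',y)$$
if $x[s]$ and $x'[s]$ have different points, and $\Phi(x,x')=0$ otherwise. Define also
$$\Psi(x,y)=\mathbb E_{x'\sim y}\,h(x',y)\Phi(x,x').$$
By (2), $|\Phi|\le1$ and $|\Psi|\le1$. We have
$$\mathbb E\Phi^2=\mathbb E\,\rho h\Psi\le(\mathbb E\,\rho\Psi^2)^{1/2},$$
$$\mathbb E\Psi^2=\mathbb E_x\,\mathbb E_{x',y}(\rho h)(x',y)\,\Phi(x,x')\,\Psi(x,y)\le\delta.$$
Let $\Theta(x,x',x'')$ be $\Phi(x,x')\Phi(x,x'')$ minus its mean over $x$. Then
$$\mathbb E(\rho-1)\Psi^2=\mathbb E_y\,\mathbb E_{x',x''\sim y}\,h(x',y)h(x'',y)\,\mathbb E_{x\sim y}\Theta(x,x',x'').$$
By Cauchy–Schwarz, the square of this is at most
$$\mathbb E_y\,\mathbb E_{x,\tilde x,x',x''\sim y}\,\Theta(x,x',x'')\Theta(\tilde x,x',x'').$$
This is $O(1/q)$, because it would vanish for four independent uniform samples. Hence $\mathbb E\Phi^2\le\sqrt\delta+o(1)$.

*Step 2: four-cycles.* Generate $x,x'$ from $\tau$ and $y,y'$ from $\tau'$, with common keys and independent seeds. Two applications of Cauchy–Schwarz give
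$$\mathbb E_{\mathbf z}\|h\|_{\mathbf z}^4\le\mathbb E\,h(x,y)h(x',y)h(x,y')h(x',y').$$
By (3), we may insert the factors $\Pi_0(x,x')$ and $\Pi_0(y,y')$, one after the other, at a cost of $o(1)$. At the same cost we may require all points to be distinct.

Where the integrand is now nonzero, the only open pairs of states are the four pairs prescribed by $\lambda$. By Lemma 5 the expectation equals
$$\mathbb E_{x,x',y,y'\in X}\;\mathbf 1_{\rm distinct}\,\Pi_0(x,x')\Pi_0(y,y')\,(\rho h)(x,y)(\rho h)(x',y)(\rho h)(x,y')(\rho h)(x',y').$$
Fix $x,x'$ with distinct points. By (2), $\rho(x,\cdot)\rho(x',\cdot)$ is a probability density under which the header is uniform. Regard $y,y'$ as independent samples from it. We can then remove the factor $\Pi_0(y,y')$, by (3), and the distinctness conditions on $y,y'$, at a cost of $o(1)$. What remains is at most $2^{K^2}\mathbb E\Phi^2$. This proves (5). ∎

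**Corollary 7.** Let $0\le d\le\Delta$, let $\lambda_i$ link $\tau_i$ to $\tau$ for $i\in[d]$, and fix $Z\subseteq X$. Put $x_i=x(\tau_i,\mathbf z,\zeta_i)$ and $x=x(\tau,\mathbf z,\zeta)$. Then the mean over $\mathbf z,\zeta_1,\dots,\zeta_d$ of
$$\Big|\,\mathbb E_\zeta\,\mathbf 1_Z(x)\prod_i(\Pi_{\lambda_i}f_c)(x_i,x)-\mathbb E_{y\in X}\,\mathbf 1_Z(y)\prod_ig_{\lambda_i,c}(x_i,y)\Big|\tag{6}$$
is at most $O(\delta^{1/8})+o(1)$.

*Proof.* In the first term, replace the factors $\Pi_{\lambda_i}f_c$ by $g_{\lambda_i,c}$ one at a time. With the keys and all seeds other than $\zeta_i,\zeta$ fixed, the mean absolute error of the $i$th replacement is at most $2^{K^2\Delta}$ times the cut norm in Lemma 6(b). The function of $x$ that remains is one of at most $(M^*)^\Delta$ fixed functions. Apply Lemma 6(a) to each of them. ∎

## 4. Choosing the colour

Let $F_\lambda(x,y)$ be the least $c$ with $g_{\lambda,c}(x,y)\ge1/r$. In this section we use only the symmetry $F_{\bar\lambda}(y,x)=F_\lambda(x,y)$. **The constants in this section therefore do not depend on $\delta$ or $m$.**

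A *port* is a pair $(x,i)\in X\times[k]$. A *list* is a sequence $\Lambda=(\mathbf e^1,\dots,\mathbf e^\ell)$ of elements of $E^r$. Write $\mathbf e[c\to e]$ for $\mathbf e$ with its $c$th entry replaced by $e$.

For $c\in[r]$ and $v\in V$, the list $\Lambda$ *serves* $(c,v)$ at the pair of ports $\{(x,i),(y,i')\}$ if for every edge $e\ni v$ there is $j\in[\ell]$ such that
$$F_\lambda(x,y)=c,\qquad\text{where }\lambda=\big(\mathbf e^j[c\to e],(i,j),(i',j)\big).\tag{7}$$
This does not depend on the order of the two ports.

**Lemma 8.** For any $v_1,\dots,v_r\in V$ there is a set of at most $\Delta^{r\ell}$ lists such that, at every pair of ports, one of them serves $(c,v_c)$ for some $c$.

*Proof.* Let $E_c$ be the set of edges at $v_c$, and take all lists with entries in $\prod_cE_c$. Fix ports $(x,i)$ and $(y,i')$. We build one list for each colour, shrinking the sets $E_c$ as we go.

At step $j$, if all $E_c$ are nonempty, give each $\mathbf e\in\prod_cE_c$ the colour $F_{(\mathbf e,(i,j),(i',j))}(x,y)$. Let $p_c$ be the proportion of colour $c$. For each $c$, averaging gives $\mathbf e\in\prod_{c'}E_{c'}$ such that $\mathbf e[c\to e]$ has colour $c$ for at least $p_c|E_c|$ edges $e\in E_c$. Make $\mathbf e$ the $j$th entry of the list for $c$. Then, for all $c$ at once, delete these edges from $E_c$.

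Each step multiplies $\prod_c|E_c|$ by at most $\prod_c(1-p_c)\le\exp(-1)$. Since $\ell>r\log\Delta$, some $E_c$ becomes empty within $\ell$ steps. The list for $c$, completed arbitrarily, serves $(c,v_c)$. ∎

**Lemma 9.** For every $0<\varepsilon<1$ there is $M$ with the following property. For every nonempty set $\Omega$ of pairs of ports, there are a map $\chi:\Omega\to[r]$ and families $\mathcal L(c,v)$ of at most $M$ lists such that, for all $c$ and $v$, some member of $\mathcal L(c,v)$ serves $(c,v)$ at all but at most $\varepsilon|\Omega|$ elements of $\chi^{-1}(c)$. The member may depend on the element.

*Proof.* Choose $M$ with $(2/\varepsilon)^r\,r\Delta^{r\ell}/M\le\varepsilon/2$. Build $\mathcal L(c,v)$ greedily, adding a list as long as one serves $(c,v)$ at $|\Omega|/M$ or more new elements. Let $\Omega(c,v)$ be the set of elements left unserved. Every list serves $(c,v)$ at fewer than $|\Omega|/M$ elements of $\Omega(c,v)$. So Lemma 8 gives
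$$\Big|\bigcap_c\Omega(c,v_c)\Big|\le r\Delta^{r\ell}|\Omega|/M\quad\text{for all }v_1,\dots,v_r.$$

For each $c$, form a union $\Omega_c$ of sets $\Omega(c,v)$ greedily, adding one as long as it contributes more than $\varepsilon|\Omega|/2$ new elements. At most $2/\varepsilon$ sets are used, so $|\bigcap_c\Omega_c|\le\varepsilon|\Omega|/2$. Also $|\Omega(c,v)\setminus\Omega_c|\le\varepsilon|\Omega|/2$ for every $v$.

Let $\chi(\omega)$ be a colour $c$ with $\omega\notin\Omega_c$, or any colour if there is none. Then $|\chi^{-1}(c)\cap\Omega(c,v)|\le\varepsilon|\Omega|$. ∎

A *profile* is a triple $(c,I,J)$, where $c\in[r]$ and $I,J$ are disjoint two-element subsets of $[k]$. There are at most $R=rk^4$ profiles. Put $\eta=1/(4R)$.

Given a profile and a family $\mathcal L_v$ of lists, call an ordered pair $(x,y)$ *$v$-good* if both of the following hold.

- **(G1)** There is $i_0\in I$ such that, for at least $b$ blocks $i$, some list in $\mathcal L_v$ serves $(c,v)$ at $\{(x,i),(y,i_0)\}$.
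- **(G2)** There is $i_0\in J$ such that, for at least $b$ blocks $i$, some list in $\mathcal L_v$ serves $(c,v)$ at $\{(x,i_0),(y,i)\}$.

**Lemma 10.** For every $0<\theta<1$ there are $0<\kappa\le1$ and $M$ with the following property. For every sufficiently large $Y_0\subseteq X$, there are a set $Y\subseteq Y_0$ with $|Y|\ge\kappa|Y_0|$, a profile, and families $\mathcal L_v$ of at most $M$ lists, such that for all $v\in V$ and all $A,A'\subseteq Y$ of size at least $\theta|Y|$, at least $\eta|A||A'|$ pairs in $A\times A'$ are $v$-good.

*Proof.* We first recall a standard fact. There is $\kappa=\kappa(R,\theta)>0$ such that every $R$-colouring of the pairs of a large set $Y_0$ has a subset $Y$ with $|Y|\ge\kappa|Y_0|$ and a colour occupying at least $|A||A'|/(2R)$ pairs of every $A\times A'$ as in the statement.

Indeed, fix a large $t$. The multicolour regularity lemma, Turán's theorem and Ramsey's theorem give $t$ disjoint sets of equal linear size which are pairwise $(1/t)$-regular, with density at least $1/R$, in one colour. Let $Y$ be their union. That colour occupies at least $(1/R-1/t)(|A||A'|-2|Y|^2/t)$ pairs of $A\times A'$, which is enough for large $t$.

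Now apply Lemma 9 with $\varepsilon=\eta\theta^2\kappa^2/k^2$ to all pairs of ports over distinct vertices of $Y_0$. For distinct $x,y\in Y_0$, let $c$ be a most frequent entry of the $k\times k$ matrix $\big(\chi(\{(x,i),(y,i')\})\big)_{i,i'}$. Call a row or column *heavy* if it has at least $b$ entries equal to $c$.

There are at least $k^2/r=2bk$ such entries, so at least $b\ge4$ rows and at least $b$ columns are heavy. Choose disjoint two-element sets $I$ and $J$, each containing the index of a heavy row and the index of a heavy column. This requirement is unchanged by transposing the matrix. So we may colour the unordered pair $\{x,y\}$ with the profile $(c,I,J)$.

The standard fact gives $Y$ and a profile $(c,I,J)$. Put $\mathcal L_v=\mathcal L(c,v)$. A pair with this profile is $v$-good unless it carries one of the exceptional pairs of ports for $(c,v)$. This excludes at most $\varepsilon k^2|Y_0|^2\le\eta|A||A'|$ of the at least $2\eta|A||A'|$ pairs in $A\times A'$ with this profile. ∎

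## 5. Cutting $H$ into pieces

Suppose that the edges of $H$ are oriented, and write $N^+$ and $N^-$ for out- and in-neighbourhoods. A *scheme* is a partition of $V$ into *pieces*, together with a set of *paid* edges, such that:

- every vertex is the head of at most $L$ paid edges;
- for every vertex $u$, the heads of the unpaid edges leaving $u$ lie in at most $L+1$ pieces.

We must build a scheme in the following game. In each round we name a nonempty set $S$ of vertices that are not yet in a piece. An opponent offers $S'\subseteq S$ with $|S'|\ge(1-\gamma')|S|$. We choose a nonempty subset of $S'$ as the next piece. Here $\gamma'=1/2$ for Theorem 1, and $\gamma'=\gamma/(\Delta+1)$ for Theorem 2.

**Lemma 11.** We can play so that the final partition belongs to a scheme.

*Proof for Theorem 1.* Let $S$ consist of all remaining vertices, and put $S_u=N^+(u)\cap S$ for $u\in V$. Start the round with no vertex marked, and repeat the following operations while possible:

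- mark a vertex $u\in V$ with $|S_u\cap S'|<\frac L{2\Delta}|S_u|$;
- delete from $S'$ a vertex with more than $L$ marked in-neighbours.

Consider the edges $u\to v$ such that $v\in S'$ at the moment when $u$ is marked. There are at most $\frac L{2\Delta}\sum_u|S_u|\le L|S|/2$ of them, and each deleted vertex is the head of more than $L$. So fewer than $|S|/2$ vertices are deleted, and the final $S'$ is nonempty.

Take this set as the next piece, and declare the edges entering its vertices from marked vertices to be paid. Each of its vertices is the head of at most $L$ paid edges.

If $u$ sends an unpaid edge to the piece, then $u$ is unmarked, so this round multiplies $|S_u|$ by at most $1-L/(2\Delta)$. This happens in at most $1+(2\Delta/L)\log\Delta\le L+1$ rounds.

*Proof for Theorem 2.* Name $V$ and take the whole offer $V_1$ as the first piece. Then name the remaining vertices one at a time, making them singleton pieces.

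The edges with head outside $V_1$ cover at most $\gamma n$ vertices. By $\gamma$-sparseness and Hall's theorem, each can be assigned to one of its endpoints so that every vertex receives at most two. Declare paid those that are assigned to their head. The unpaid edges leaving a vertex then go to $V_1$ and at most two other pieces. ∎

## 6. The embedding

### 6.1 Constants and orientation

Put $T=2(\Delta^2+1)$, $B=4T/\gamma'$ and $p^*=R(\Delta+1)$. For $p=1,\dots,p^*$ in turn, do the following.

- Choose $\theta_p>0$ sufficiently small in terms of the constants already chosen. The requirement appears in the proof of Lemma 12.
- Let $\kappa_p$ and $M_p$ be given by Lemma 10 for $\theta=\theta_p\kappa_1\cdots\kappa_{p-1}$.
- Put $Q_p=r^{TM_p\Delta\ell k^2}$ and $\beta_p=\theta_p\big/\big(2Q_p(2^{K^2}r)^\Delta\big)$.

After this, choose $\delta$ sufficiently small, then $m$ sufficiently large, and finally let $n$ be sufficiently large.

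Starting from $X$, apply Lemma 10 with the parameters of $p=p^*,p^*-1,\dots,1$ in turn, each time inside the set just obtained. Let $Y$ be the final set, and put
$$\mu=|Y|/|X|\ge\kappa_1\cdots\kappa_{p^*}.$$
Some $\Delta+1$ of the indices $p$ produce the same profile $(c,I,J)$. We shall embed $H$ in colour $c$.

Take a proper vertex colouring $v\mapsto p(v)$ of $H$ by these indices, and orient each edge $u\to v$ so that $p(u)<p(v)$. Let $\mathcal L_v$ be the family produced for $v$ at index $p(v)$, and define $v$-goodness using it. The set $Y$ has relative size at least $\kappa_1\cdots\kappa_{p-1}$ in the set produced at index $p$. Hence:

> **(∗)** If $A,A'\subseteq Y$ have size at least $\theta_{p(v)}|Y|$, then at least $\eta|A||A'|$ pairs in $A\times A'$ are $v$-good.

A *$v$-label* is a label of the form in (7), with $\Lambda\in\mathcal L_v$ and $e\ni v$. There are at most $M_{p(v)}\Delta\ell k^2$ of them.

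Put $\phi'(\mathbf e)=\sum_{c'\ne c}\phi_{c'}(e_{c'})$. Then
$$\phi(\mathbf e[c\to uv])=\phi_c(u)+\phi_c(v)+\phi'(\mathbf e).\tag{8}$$

### 6.2 Bad events

A *packet* consists of a *reference vertex* $y\in Y$ and keys $z_{i,j}$ for $0\le i\le k$ and $j\in[\ell]$. In a random packet these are independent and uniform.

Fix $v\in V$ and put $p=p(v)$. The *experiment of $v$* consists of $T$ independent random packets and an independent random seed $\zeta_u$ for each $u\in N^-(v)$. Denote the reference vertices by $y^1,\dots,y^T$ and the family of keys by $\mathbf z$.

A *$u$-template* is a template on these keys in which every shift is $\phi_c(u)$ or $\phi_c(u)+\phi'(\mathbf e)$, where $\mathbf e$ is an entry of a list in $\mathcal L_w$ for some $w\in\{u\}\cup N^-(u)$.

A *history* specifies a $u$-template $\tau_u$ and a $u$-label $\lambda_u$ for each $u\in N^-(v)$. The number of histories is bounded in terms of $\Delta,r,M_1,\dots,M_{p-1}$ only. Given a history, put $x_u=x(\tau_u,\mathbf z,\zeta_u)$ and
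$$D=\{x\in Y:F_{\lambda_u}(x_u,x)=c\text{ for all }u\in N^-(v)\},$$
$$D'=\{x\in D:(x,y^t)\text{ is $v$-good for all }t\in[T]\}.$$
Partition $Y$ into at most $Q_p$ *cells* according to the values $F_\lambda(x,y^t)$, over all $v$-labels $\lambda$ and all $t\in[T]$.

Let $\mathcal B_v$ be the event that one of the following holds for some history.

- **(B1)** All $x_u$ lie in $Y$, some $y^t$ lies in $D$, and $|D'|<\theta_p|Y|$.
- **(B2)** For some cell $Z$ and some $v$-template $\tau$ such that each $\lambda_u$ links $\tau_u$ to $\tau$, the quantity (6) exceeds $\beta_p\mu$.

**Lemma 12.** $\displaystyle\mathbb P(\mathcal B_v)<B^{-T}\prod_{u\in N^-(v)}\frac{\beta_{p(u)}\mu}{2\Delta}$.

*Proof.* Let $d=|N^-(v)|$, and fix a history. By Lemma 6(a), all $x_u$ lie in $Y$ with probability $\mu^d+o(1)\le2\mu^d$. Condition on the keys and seeds. This determines $D$ and leaves the $y^t$ independent and uniform in $Y$.

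If $|D|<\eta^{-T}\theta_p|Y|$, then some $y^t$ lies in $D$ with probability at most $T\eta^{-T}\theta_p$.

Otherwise, expose the $y^t$ in order, each time keeping those $x\in D$ for which $(x,y^t)$ is $v$-good. As long as the current set has size at least $\theta_p|Y|$, (∗) shows that a step keeps less than an $\eta$-fraction with probability at most $\theta_p$. So $|D'|<\theta_p|Y|$ with probability at most $T\theta_p$.

Thus (B1) has probability at most $2T\eta^{-T}\theta_p\mu^d$ for each history. The bound on the number of histories and the constants $\beta_{p(u)}$ were fixed before $\theta_p$, and the claimed bound also contains the factor $\mu^d$. So we can choose $\theta_p$ to make (B1) contribute less than half of the claimed bound.

For (B2), condition on the reference vertices, which determine the cells. Apply Corollary 7, Markov's inequality and a union bound. The numbers of histories, cells and templates, and also $1/\beta_1,\dots,1/\beta_{p^*}$ and $1/\mu$, are bounded independently of $\delta,m,n$. So (B2) contributes less than half of the claimed bound when $\delta$ is small and $m,n$ are large. ∎

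We now fix the variables of all the experiments, one by one. The *risk* of $v$ is the probability of $\mathcal B_v$ conditional on the values fixed so far.

### 6.3 Choosing pieces and packets

Let $\Sigma$ be the set of sums of at most $6r$ elements $\phi_{c'}(w)$, including the empty sum. Call two keys $z,z'$ *far* if
$$z(\alpha,\alpha')+z'(\alpha,\alpha')\notin\Sigma+\mathcal U\quad\text{for all }\alpha,\alpha'\in\mathbb F_q.$$
Since $q^2\le|W|^{1/8}$, a random key fails to be far from a given key with probability at most
$$q^2(rn+1)^{6r}16^m|W|^{-1/4}=O_{m,r}(n^{-2}).$$

We shall give one packet to each piece and one to each vertex. Whenever a packet is given to a vertex within distance two of $v$, or to a piece containing such a vertex, $v$ *records* it as the next packet of its experiment. Each $v$ records at most $T$ packets.

Suppose that $u$ still lacks a piece or its own packet. Call a packet *acceptable to $u$* if, for every $v$ within distance two of $u$, recording it would multiply the risk of $v$ by at most $B$. By Markov's inequality, a random packet is unacceptable to $u$ with probability at most $T/B=\gamma'/4$.

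So for any nonempty set $S$ of such vertices, a random packet is acceptable to at least $(1-\gamma')|S|$ of them with probability at least $3/4$. Only $O(n)$ keys are ever given out. So with probability $1-O(1/n)$ the keys of the packet are also far from each other and from all earlier keys. Hence a packet with both properties exists.

Play the game of Lemma 11. When $S$ is named, take such a packet, offer the vertices to which it is acceptable, and give it to the resulting piece. This produces a scheme. Then give each vertex $u$ its own packet in the same way, using $S=\{u\}$. Finally, for each $v$ separately, fix any remaining packets of its experiment so that its risk does not increase. These last packets are not given out.

All keys given out are now pairwise far. By Lemma 12, every vertex $v$ satisfies
$$\operatorname{risk}(v)<\prod_{\substack{u\in N^-(v)\\ \zeta_u\text{ not yet fixed}}}\frac{\beta_{p(u)}\mu}{2\Delta}.\tag{9}$$
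Write $\pi(v)$ for the piece containing $v$, and $y(v)$ for the reference vertex of that piece. Write $z^\pi_{i,j}$ and $z^v_{i,j}$ for the keys of a piece $\pi$ and of a vertex $v$.

### 6.4 Choosing templates and seeds

We build a template $\tau_v$ for each $v$, block by block. Initially we fill four blocks. Slot $(i,j)$ gets the key $z^{\pi(v)}_{0,j}$ if $i\in I$, and the key $z^v_{0,j}$ if $i\in J$. In both cases the shift is $\phi_c(v)$.

Process the vertices in increasing order of $p(v)$. Processing $v$ will complete $\tau_v$ and fix a seed $\zeta_v$, which together generate a vertex $x_v\in Y$. We maintain (9) and the following two properties for every processed $v$.

1. For each edge $u\to v$, the pair $x_ux_v$ is an edge of colour $c$.
2. For each edge $v\to w$, we have chosen a $v$-label $\lambda_{vw}$ with $F_{\lambda_{vw}}(x_v,y(w))=c$. It links $\tau_v$ to $\tau_w$ through slots that are already filled.

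It will be clear from the construction that $\tau_u$ has the shifts permitted in a $u$-template. It will use only the packets of $u$, of its neighbours, and of their pieces. These packets are recorded by $u$ and by all its neighbours. Hence, when we reach $v$, the templates $\tau_u$ and labels $\lambda_{uv}$ for $u\in N^-(v)$ form a history in the experiment of $v$.

**Choosing a cell.** Put $p=p(v)$. All variables of the experiment of $v$ are now fixed, and its risk is less than $1$ by (9). So $\mathcal B_v$ does not occur.

By property 2 for the in-neighbours of $v$, we have $y(v)\in D$. Since (B1) fails, $|D'|\ge\theta_p|Y|$. Choose a cell $Z$ with $|Z\cap D'|\ge\theta_p|Y|/Q_p$, and choose $x^\circ\in Z\cap D'$. Then $(x^\circ,y(w))$ is $v$-good for every $w\in N^+(v)$.

**Unpaid edges.** Consider in turn each piece $\pi$ that receives an unpaid edge from $v$, and let $y$ be its reference vertex. By (G1), choose $i_0\in I$, an unfilled block $i$ of $\tau_v$, and a list $(\mathbf e^j)_j\in\mathcal L_v$ serving $(c,v)$ at $\{(x^\circ,i),(y,i_0)\}$.

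For each $j$, give slot $(i,j)$ of $\tau_v$ the key $z^\pi_{0,j}$ and the shift $\phi_c(v)+\phi'(\mathbf e^j)$. For every unpaid edge $v\to w$ with $w\in\pi$, let $\lambda_{vw}$ be a label supplied by (7).

**Paid edges.** Consider in turn each paid edge $v\to w$. By (G2), choose $i_0\in J$, an unfilled block $i$ of $\tau_w$, and a list $(\mathbf e^j)_j\in\mathcal L_v$ serving $(c,v)$ at $\{(x^\circ,i_0),(y(w),i)\}$.

For each $j$, give slot $(i,j)$ of $\tau_w$ the key $z^v_{0,j}$ and the shift $\phi_c(w)+\phi'(\mathbf e^j)$. Let $\lambda_{vw}$ be a label supplied by (7).

**Completing the template.** Over the whole process, the steps described so far fill at most $4+(L+1)+L=b$ blocks of any template. So one of the $b$ blocks offered by (G1) or (G2) is always unfilled when it is needed.

Give each remaining slot $(i,j)$ of $\tau_v$ the key $z^v_{i,j}$ and the shift $\phi_c(v)$. Each key $z^{\pi(v)}_{0,j}$ is used at most three times in $\tau_v$, and every other key at most twice. So $\tau_v$ is a $v$-template.

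By (8), each $\lambda_{vw}$ links $\tau_v$ to $\tau_w$. Since $Z$ is the cell of $x^\circ$, we have $F_{\lambda_{vw}}(x,y(w))=c$ for every $x\in Z$. So property 2 will hold provided $x_v\in Z$.

**Choosing the seed.** For $y\in D$ we have $g_{\lambda_{uv},c}(x_u,y)\ge1/r$ for all $u\in N^-(v)$. Therefore
$$\mathbb E_{y\in X}\,\mathbf 1_Z(y)\prod_{u\in N^-(v)}g_{\lambda_{uv},c}(x_u,y)\ge\frac{\theta_p\mu}{Q_pr^\Delta}=2\cdot2^{K^2\Delta}\beta_p\mu.$$
Now (B2) fails, and each factor $\Pi_\lambda$ is at most $2^{K^2}$. So with probability at least $\beta_p\mu$, a random seed generates from $\tau_v$ a vertex of $Z$ that is joined in colour $c$ to every $x_u$ with $u\in N^-(v)$.

For each $w\in N^+(v)$, a random seed multiplies the risk of $w$ by more than $2\Delta/(\beta_p\mu)$ with probability at most $\beta_p\mu/(2\Delta)$. There are at most $\Delta$ such $w$. Hence some seed $\zeta_v$ gives $x_v\in Z$ and property 1 while preserving (9). This completes the step.

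### 6.5 The copy is induced

We have mapped every edge of $H$ to an edge of colour $c$. Let $u\ne v$ be vertices of $H$.

Suppose that $x_u=x_v$. Consider a slot $(i,j)$ with $i\in J$, and let $a$ and $\alpha$ be its type and point. Evaluating its polynomial at $\alpha$ gives
$$z^u_{0,j}(\alpha,\alpha)+z^v_{0,j}(\alpha,\alpha)\in\phi_c(u)+\phi_c(v)+U_a\subseteq\Sigma+\mathcal U.$$
This is impossible, because the two keys are far. So the map is injective.

Suppose now that $x_ux_v\in E(\Gamma)$, as witnessed by a label $(\mathbf e,s,s')$. Let $z,\sigma,\alpha$ be the key, shift and point in slot $s$ of $x_u$, and let $z',\sigma',\alpha'$ be those in slot $s'$ of $x_v$. The two types are open and the keys are symmetric, so the definition of $\rho$ gives
$$z(\alpha,\alpha')+z'(\alpha,\alpha')+\sigma+\sigma'+\phi(\mathbf e)\in\mathcal U.$$
The element $\sigma+\sigma'+\phi(\mathbf e)$ is a sum of at most $6r$ terms $\phi_{c'}(w)$. Since distinct keys are far, $z=z'$. Hence $\sigma+\sigma'+\phi(\mathbf e)\in\mathcal U$.

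By (4), every pair $(c',w)$ occurs in this sum an even number of times. The terms with $c'=c$ are $\phi_c(u)$, $\phi_c(v)$ and the two terms of $\phi_c(e_c)$. Therefore $uv=e_c\in E$.

So $v\mapsto x_v$ is an induced embedding of $H$ in $\Gamma$ with all edges of colour $c$. The colouring was arbitrary and $|X|\le Cn^{728rK}$, so Theorems 1 and 2 follow. ∎
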